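\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
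\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ra}{\rightarrow}
\newcommand{\ol}{\overline}

\title{Malle's conjecture with multiple invariants for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Gundlach's multi-invariant version of Malle's conjecture for all finite nilpotent groups over all number fields. The leading constant is explicit, and the bounds on the invariants may grow at unrelated rates. We also count all \'etale extensions with a given nilpotent group, and deduce asymptotics for single invariants such as the product of the ramified primes.
\end{abstract}

\section{Introduction}

Throughout, $K$ is a number field and $G$ is a finite group of order $n>1$.

The group $U_n=\Gal(K(\mu_n)|K)\subseteq(\Z/n\Z)^\times$ permutes the nontrivial conjugacy classes of $G$ by taking powers. Its orbits $c_1,\dots,c_m$, viewed as subsets of $G$, correspond to the nontrivial ramification types of \cite{Gun}. For a $G$-extension $L|K$, the invariant $\inv_i(L)$ is the product of the norms of the tamely ramified primes of type $c_i$. Refining a question of Ellenberg and Venkatesh \cite[Question 4.5]{EV}, Gundlach proposed the following in \cite[Conjecture 1.5]{Gun}:

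\begin{conjecture}\label{conj}
For every $0<\delta<1$, the number of $G$-extensions $L|K$ with $\delta X_i<\inv_i(L)\leq X_i$ for all $i$ is asymptotic to a positive constant times $X_1\cdots X_m$ as $\min_iX_i\ra\infty$.
\end{conjecture}

Behind the conjecture is the following prediction \cite[Heuristics 1.2 and 1.3]{Gun}. For $T\subsetneq\{1,\dots,m\}$ and fixed numbers $x_i$ ($i\in T$), one should have
\begin{equation}\label{heuristic}
\sum_{\substack{\text{\'etale $G$-ext. }L|K:\\ \inv_i(L)=x_i\ (i\in T)\\ \inv_i(L)\leq X_i\ (i\notin T)}}\frac1{\#\mathrm{Aut}(L)}\sim C\prod_{i\notin T}X_i .
\end{equation}
This is false for some groups. The main theorem of \cite{Gun} is that (\ref{heuristic}), and hence Conjecture~\ref{conj}, holds when $G$ is abelian. Over $\Q$, Shankar and Thorne \cite{ST} treated $S_3$, Hansen and Zanoli \cite{HZ} treated $D_4$ when the $X_i$ grow at comparable rates, and Hansen \cite{Han} recently treated $Q_8$ without such a restriction. Loughran and Santens \cite{LS1,LS2} have predicted leading constants in terms of Brauer groups. We prove:

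\begin{theorem}\label{main}
Let $G$ be any finite nilpotent group and $K$ any number field.
\begin{enumerate}[label=\alph*)]
\item Conjecture \ref{conj} holds.
\item Restrict the sum in (\ref{heuristic}) to fields that are linearly disjoint from $K(\mu_n)$. For some $\varepsilon>0$ and $C\geq0$, and all $X_i\geq3$, it then equals
\[
\Big(C+O\big((\log\min_{i\notin T}X_i)^{-\varepsilon}\big)\Big)\prod_{i\notin T}X_i .
\]
We have $C>0$ unless the sum is empty for all $X_i$. If $T=\emptyset$, then $C>0$.
\end{enumerate}
\end{theorem}

Theorem \ref{general} below is a version with local conditions, and its constant is given in (\ref{constant}).

The remaining extensions can be counted as well. For a homomorphism $f:\Gal(\ol K|K)\ra G$, let $D(f)\subseteq G\times U_n$ be the image of $(f,\chi)$, where $\chi$ is the cyclotomic character. Call the subgroups of this form \emph{realized}. The group $G\times U_n$ acts on the set $G$ by $(h,u)*g=hg^{1/u}h^{-1}$. Let $b_i(D)$ be the number of $D$-orbits in $c_i\cap D$, where we identify $G$ with $G\times1$.

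\begin{theorem}\label{etale}
Let $G$ be nilpotent and $T=\emptyset$. There are constants $C_D>0$ such that, as $\min_iX_i\ra\infty$, the sum in (\ref{heuristic}) is asymptotic to
\[
\sum_{D\textnormal{ realized}}C_D\prod_{i:\,b_i(D)>0}X_i(\log X_i)^{b_i(D)-1}.
\]
In particular, (\ref{heuristic}) holds for $T=\emptyset$ if and only if $b_i(D)\leq1$ for all $i$ and all realized $D$.
\end{theorem}

The last condition is automatic for abelian groups. For a single invariant, we obtain:

\begin{corollary}\label{single}
Let $G$ be nilpotent and let $D$ be realized with $D\cap G\neq1$. Let $h_1,\dots,h_m>0$, and let $\inv(f)$ be $\prod_i\inv_i(f)^{h_i}$ times a positive factor that depends only on the conjugacy classes of the restrictions of $f$ at finitely many fixed places. Then
\[
\#\{f\mid D(f)=D,\ \inv(f)\leq X\}\sim CX^{1/a}(\log X)^{b-1}
\]
with $C>0$, $a=\min\{h_i\mid b_i(D)>0\}$ and $b=\sum_{i:\,h_i=a}b_i(D)$.
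\end{corollary}

For the product of the ramified primes over $\Q$, this proves \cite[Conjecture 1.4]{KP2} of Koymans and Pagano whenever the family in question is nonempty. Earlier results on nilpotent extensions ordered by one invariant include \cite{KM,KP1,ALWW,AB}.

We prove nothing about groups that are not nilpotent. (For arbitrary $G$, Conjecture \ref{conj} implies a positive answer to the inverse Galois problem.) Also, our error term is weaker than the power saving that Hansen obtains for $Q_8$.

The proof goes as follows. We fix all ramified primes but a bounded number. Whether a homomorphism with given inertia exists is decided by the relations in Koch's presentation \cite{Koch} of a pro-$\ell$ Galois group. (Compare the parametrization in \cite{KP1}.) In Section \ref{sec-pres}, we normalize this presentation so that the reciprocity law becomes an identity in a free group. We then compare it with a random presentation satisfying the same identity. Only part of the data in the presentation consists of Frobenius elements that we can prove to be equidistributed. The main point, Lemma~\ref{crossing}, is that the rest has no effect on the count once each type occurs at several of the varying primes.

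Several ideas come from elsewhere. Random presentations of this kind were proposed as a heuristic by Boston and Ellenberg \cite{BE}. Differencing over boxes of primes is taken from Smith's method \cite{Smi}. Lemma \ref{crossing} is modeled on the self-crossings in Milnor's theory of link homotopy \cite{Milnor}. The main term has the form proposed in \cite{LS1,LS2}. Our large sieve is of a standard kind; see \cite{LTZ} for sharper inequalities.

\paragraph{Notation} Subgroups are closed, homomorphisms are continuous, and $[a,b]=aba^{-1}b^{-1}$. We write $\Gamma_K$ and $\Gamma_v$ for the absolute Galois groups of $K$ and $K_v$, and $\Gamma_S$ for the largest quotient of $\Gamma_K$ unramified outside $S$. We fix $\ol K\subseteq\CC$, and let $\mu$ be the group of roots of unity whose order divides a power of $n$. From now on, $G$ is nilpotent of class $k_0$. Implied constants may depend on $K$, $G$ and the set $S_0$ below.

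\section{Invariants}\label{sec-inv}

Whenever it makes sense, we write $h*g=hg^{1/\chi(h)}h^{-1}$. For a place of $\ol K$ above a prime $\p\nmid n$, let $\varphi_\p$ be a Frobenius element. Let $\tau_\p$ be the generator of the quotient $\prod_{\ell\mid n}\Z_\ell(1)$ of the inertia group that corresponds to $(e^{2\pi i/k})_k$. Then $\varphi_\p*\tau_\p=\tau_\p$. Moving the place by $\sigma\in\Gamma_K$ replaces $(\tau_\p,\varphi_\p)$ by $(\sigma*\tau_\p,\sigma\varphi_\p\sigma^{-1})$.

Fix a subgroup $D\subseteq G\times U_n$ that surjects onto $U_n$. Homomorphisms from Galois groups to $D$, or to $D/N$ with $N\subseteq D\cap G$, are always required to induce the cyclotomic character on $U_n$.

\begin{definition}
A \emph{type} is an orbit of $D$ on $(D\cap G)\setminus\{1\}$ under $*$. A homomorphism $f$ to $D$ has type $c$ at $\p\nmid n$ if $f(\tau_\p)\in c$.
\end{definition}

For $D=G\times U_n$, the types are $c_1,\dots,c_m$. Nilpotence has two consequences. First, if $f$ has type $c$ at $\p$, then $\Nm(\p)\equiv1\bmod\ell$ for each prime $\ell$ dividing the order of the elements of $c$. We call such primes $\p$ \emph{suitable for $c$}. Second, let $N$ be the subgroup generated by a set $\cC$ of types. Passing to the abelianization of $D$ shows:
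\begin{equation}\label{generate}
\text{A subgroup of $D$ that surjects onto $D/N$ and meets every $c\in\cC$ equals $D$.}
\end{equation}
The same holds for the $\ell$-parts of $D$, $N$ and the types.

Fix a finite set $S_0$ of places containing those dividing $n\infty$. We assume that the primes above $S_0$ generate the class group of $K(\mu_\ell)$ for each $\ell\mid n$. For $v\in S_0$, let $\Omega_v$ be a set of homomorphisms $\Gamma_v\ra D$ that is closed under conjugation. Let $\fa_c(f)$ be the product of the primes outside $S_0$ at which $f$ has type $c$.

\begin{theorem}\label{general}
Let $\cC_0$ be a nonempty set of types and let $X_c\geq3$ for $c\in\cC_0$. Let $\cN(X)$ be the number of surjections $f:\Gamma_K\ra D$ such that $f|_{\Gamma_v}\in\Omega_v$ for $v\in S_0$, $\Nm(\fa_c(f))\leq X_c$ for $c\in\cC_0$, and $\fa_c(f)=1$ for $c\notin\cC_0$. Then
\[
\cN(X)=\Big(C+O\big((\log\min_cX_c)^{-\varepsilon}\big)\Big)\prod_{c\in\cC_0}X_c
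\]
for some $\varepsilon>0$, with $C$ as in (\ref{constant}).
\end{theorem}

The proof occupies Sections \ref{sec-brauer} to \ref{sec-proof}.

\section{Brauer classes}\label{sec-brauer}

Let $S\supseteq S_0$ be finite. For a prime $\ell\mid n$, put $K'=K(\mu_\ell)$ and $\Delta=\Gal(K'|K)$. Let $\Pi_S$ be the Galois group of the maximal pro-$\ell$ extension of $K'$ unramified outside $S$. The group of this extension over $K$ is $\cG_S=\Pi_S\rtimes\Delta$, and we choose these splittings compatibly for all $S$. Since $\#\Delta$ divides $\ell-1$, any extension of $\Delta$ by a pro-$\ell$ group is pro-supersolvable. We use the following facts from \cite[\S\S VIII.3, VIII.6, X.4]{NSW}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The kernel of $\Gamma_S\ra\cG_S$ has trivial cohomology with coefficients in $\FF_\ell$ in all positive degrees (Neumann's theorem).
\item\label{F2} $H^3(\Gamma_S,\mu)=\bigoplus_{v\text{ real}}H^3(K_v,\mu)=0$.
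\item\label{F3} For $j=1,2$, the map $H^j(\Pi_S,\mu_\ell)\ra\bigoplus_{w\mid S}H^j(K'_w,\mu_\ell)$ is injective. For $j=1$, its source is $\mathcal O_{K',S}^\times\otimes\FF_\ell$, and its image is its own orthogonal complement for the sum of the local pairings. (This uses the assumption on the class group.)
\end{enumerate}

Consider an equivariant surjection $F\ra\Pi_S$ from a free pro-$\ell$ group, with kernel $R$, and put $\cF=F\rtimes\Delta$. The Hochschild--Serre spectral sequence, \ref{F1} and \ref{F2} give
\begin{equation}\label{vanish}
H^1(\cG_S,\Hom(R,\mu_{\ell^\infty}))\cong H^3(\cG_S,\mu_{\ell^\infty})=0 .
\end{equation}

Let $N$ be generated by a set $\cC$ of types, and let $\bar f:\Gamma_S\ra D/N$ be surjective. Put
\[
E_S=\Gamma_S\times_{D/N}D,\qquad \cB_S=H^2(E_S,\mu)/\operatorname{im}H^2(\Gamma_S,\mu),\qquad w(\bar f)=\frac{\#N}{\#\Hom_{E_S}(N,\mu)} .
\]
A class $b\in H^2(E_S,\mu)$ defines an extension $\widetilde E$ of $E_S$ by $\mu$. The group $E_S$ acts through $*$ on the preimage $\widetilde N$ of $N$. This action commutes with taking powers and with multiplication by $\mu$. If $h\in E_S$ and $g\in N$ satisfy $h*g=g$, we define $\langle h,g\rangle_b\in\mu$ by
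\[
h*\tilde g=\langle h,g\rangle_b\,\tilde g .
\]
This symbol is multiplicative in $h$ and depends only on the image of $b$ in $\cB_S$. It is an $n$-th root of unity, since $\tilde g^n\in\mu$. If $h$ acts trivially on $\mu$, it is the commutator $[\tilde h,\tilde g]$.

\begin{lemma}\label{descent}
Let $E_\cF=\cF\times_{D_\ell/N_\ell}D_\ell$, where the subscript denotes the $\ell$-part, and view $R$ as the subgroup $R\times1$. Inflation identifies the $\ell$-part of $\cB_S$ with the group of classes $b\in H^2(E_\cF,\mu_{\ell^\infty})$ such that $\langle R,N_\ell\rangle_b=1$.
\end{lemma}
\begin{proof}
By \ref{F1}, we may replace $\Gamma_S$ by $\cG_S$ and $E_S$ by $E_\cF/R$. The kernel of inflation consists of the transgressions of $\Hom_\cF(R,\mu_{\ell^\infty})$. These are exactly the classes coming from $\cG_S$.

A class is inflated if and only if $R$ lifts to a normal subgroup of $\widetilde E$. Such a lift commutes with $\widetilde N_\ell$. Conversely, suppose that $\langle R,N_\ell\rangle_b=1$. As $R$ is free, its lifts form a torsor under $\Hom(R,\mu_{\ell^\infty})$. Conjugation acts on this torsor through $E_\cF/RN_\ell=\cG_S$, so (\ref{vanish}) provides a fixed point.
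\end{proof}

Taking $F$ of rank $O(\#S)$, we see from the spectral sequence for $E_\cF\ra\cF$ that $\#\cB_S\leq e^{O(\#S)}$. Taking $F\ra\Pi_{S'}\ra\Pi_S$ for $S'\supseteq S$, we see that $\cB_S\subseteq\cB_{S'}$. Call $b\in\cB_{S'}$ \emph{ramified} at $\p\in S'\setminus S$ if an inertia group at $\p$ pairs nontrivially with $N$. By the lemma, $b\in\cB_S$ if and only if $b$ is ramified at no such $\p$.

A lift $y:\Gamma_v\ra D$ of $\bar f|_{\Gamma_v}$ gives a map $\Gamma_v\ra E_S$. Let $(b,y)_v\in\mu$ be $\exp(\pm2\pi i\,t)$, where $t$ is the local invariant of $y^*b\in H^2(K_v,\mu)$. At a tame place, the invariant is the value of the residue at Frobenius. We can therefore fix the sign, once for all places, so that
\begin{equation}\label{tame}
(b,y)_\p=\langle y(\varphi_\p),y(\tau_\p)\rangle_b\qquad\text{for }\p\notin S.
\end{equation}
For a set $\Omega_v$ closed under conjugation, put
\[
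a_b(\Omega_v)=\frac1{\#N}\sum_{y\in\Omega_v\text{ lifting }\bar f}(b,y)_v=O(1).
\]
This does not depend on the place of $\ol K$ above $v$. By reciprocity, $\prod_{v\in S}a_b(\Omega_v)$ depends only on the image of $b$ in $\cB_S$. If $\p\notin S$ and $\Omega_\p$ consists of all homomorphisms of type $c$, we write $a_{b,c}(\p)$ for $a_b(\Omega_\p)$.

We say that an Artin representation has \emph{level $B$} if its image is supersolvable, and its dimension and the order of its image are at most $B$.

\begin{lemma}\label{artin}
For $b\in\cB_S$ and $c\in\cC$, there is a representation $\varrho_{b,c}$ of $\Gamma_S$ of level $O(1)$ with the following properties.
\begin{enumerate}[label=\alph*)]
\item Its trace at $\varphi_\p$ is $a_{b,c}(\p)$ for all $\p\notin S$.
\item It contains the trivial representation at most once. It does so if and only if $\langle h,g\rangle_b=1$ whenever $g\in c$ and $h*g=g$.
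\item Let $\bar f$ be unramified and $b$ ramified at $\p\notin S_0$. Then, for some $c\in\cC$, all irreducible constituents of $\varrho_{b,c}$ are ramified at $\p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde c\subseteq\widetilde N$ be the preimage of $c$, and let $A=\CC[\tilde c]\otimes_{\CC[\mu]}\CC$. As $E_S$ is transitive on $c$, the representation $A$ is induced from the character $\langle\cdot,g\rangle_b$ of the stabilizer of any $g\in c$. Hence its image has bounded order. The image is supersolvable because the action factors through $\prod_\ell\cG_S\times_{D_\ell/N_\ell}D_\ell$. Let $\varrho_{b,c}=A^N$. Then a) follows from (\ref{tame}), and b) from Frobenius reciprocity.

In c), consider the normal subgroup generated by inertia at $\p$. Its pairing with $N$ is a commutator pairing, so it is multiplicative in both arguments. It is therefore nontrivial on an element of some $c\in\cC$, and then on every element of $c$. So this normal subgroup has no invariants in $A$.
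\end{proof}

Let $\cB^{\mathrm{nr}}$ be the group of classes that satisfy the condition in b) for all $c\in\cC$. By c), it does not change when $S$ is enlarged. For $\cC=\cC_0$, we now define
\begin{equation}\label{constant}
C=\sum_{\bar f}w(\bar f)\bigg(\sum_{b\in\cB^{\mathrm{nr}}}\prod_{v\in S_0}a_b(\Omega_v)\bigg)\lim_{s\ra1^+}(s-1)^{\#\cC_0}\prod_{\p\notin S_0}\Big(1+\sum_{c\in\cC_0}\frac{a_{0,c}(\p)}{\Nm(\p)^s}\Big),
\end{equation}
where $\bar f$ runs over the finitely many surjections $\Gamma_{S_0}\ra D/N$.

\begin{lemma}\label{positive}
We have $C\geq0$. We have $C>0$ if some $f:\Gamma_K\ra D$ is surjective modulo $N$, lies in $\Omega_v$ for all $v\in S_0$, and has only types from $\cC_0$ outside $S_0$.
\end{lemma}
\begin{proof}
The limit is positive by Lemma \ref{artin}. The sum over $b$ is a positive multiple of the number of tuples of lifts $y_v\in\Omega_v$ with $\prod_{v\in S_0}(b,y_v)_v=1$ for all $b\in\cB^{\mathrm{nr}}$. By reciprocity and (\ref{tame}), the restrictions of $f$ form such a tuple.
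\end{proof}

\begin{example}
Take $K=\Q$, $G=Q_8$, $D=G\times U_n$, all types, and no conditions at $S_0=\{2,\infty\}$. There are $2$ local homomorphisms at $\infty$ and $224$ at $2$. The term $b=0$ is $\frac78\prod_{p>2}(1-\frac1p)^4(1+\frac4p)$, which is the constant in \cite[Theorem 1.4]{Han}.
\end{example}

\section{Presentations}\label{sec-pres}

In this section and the next, we fix $S\supseteq S_0$ and $\ell\mid n$, and we write $\mu,\chi,D,N$ for their $\ell$-parts. Free groups and free products are pro-$\ell$.

Let $\Delta$ act on a pro-$\ell$ group $H$ and let $\psi:\Delta\ra\Z_\ell^\times$ be a character. We call $u\in H$ a \emph{$\psi$-element} if $\sigma(u)=u^{\psi(\sigma)}$ for all $\sigma$. Let $e_\psi(u)$ be the limit obtained by iterating $u\mapsto\prod_\sigma\sigma(u)^{1/(\psi(\sigma)\#\Delta)}$, with the factors in a fixed order. Induction along a central series shows that the limit exists, is a $\psi$-element, and equals $u$ if $u$ is one. The map $e_\psi$ commutes with equivariant homomorphisms.

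The same induction shows the following for a finite stable normal subgroup $Z$. Each $\psi$-element of $H/Z$ lifts to exactly $|Z|_\psi$ $\psi$-elements, where $|Z|_\psi$ is the product of the orders of the $\psi$-eigenspaces along a stable central series of $Z$. Hence the uniform distribution on the $\psi$-elements of a coset makes sense, even for infinite $Z$.

Let $M\subseteq\ker\chi$ be a normal pro-$\ell$ subgroup of a group with a character $\chi$. We write $M^*$ for the subgroup generated by all $(\gamma*u)u^{-1}$, with $u\in M$ and $\gamma$ in the ambient group. Thus $M/M^*$ is the largest quotient on which conjugation acts through $\chi$. It is abelian and centralized by $\ker\chi$.

\subsection*{The local relations}

For $v\in S$, let $w\mid v$ be a place of $K'$ with decomposition group $\Delta_v$, and let $\Pi_w$ be the maximal pro-$\ell$ Galois group of $K'_w$. By the Schur--Zassenhaus theorem, we can choose the place of $\ol K$ so that the map $\Pi_w\rtimes\Delta_v\ra\cG_{S'}$ respects the splittings for all $S'$. The group $\Pi_w$ is a Demushkin group, or has order at most $2$ \cite[\S VII.5]{NSW}. Choose an equivariant minimal presentation $F_v\ra\Pi_w$ with kernel $R_v$.

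By Kummer theory, all crossed homomorphisms $F_v\ra\mu$ factor through $\Pi_w$. Hence the equivariant maps $\theta:R_v\ra\mu$ correspond, by pushout, to the classes in $H^2(K_v,\mu)=H^2(K'_w,\mu)$. So $R_v$ is normally generated by a $\chi$-element $r_v$ (for $\Delta_v$) such that
\begin{equation}\label{normalize}
\theta(r_v)\text{ is the local invariant of the class of $\theta$ in $H^2(K_v,\mu)$,}
\end{equation}
written as a root of unity as in Section \ref{sec-brauer}. If $K'_w=\CC$, then $r_v=1$.

Let $\Lambda_\emptyset$ be the free product, over $v\in S$, of $[\Delta:\Delta_v]$ copies of $F_v$, with the induced action of $\Delta$. The natural map $\iota:\Lambda_\emptyset\ra\Pi_S$ is surjective by \ref{F3}. We lift an eigenbasis of the Frattini quotient that contains a basis of the kernel of the induced map on Frattini quotients. This gives
\[
\Lambda_\emptyset=F_\emptyset*\langle z_1,\dots,z_d\rangle,
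\]
where $z_a$ is a $\psi_a$-element and $\pi_\emptyset=\iota|_{F_\emptyset}$ is an equivariant minimal presentation of $\Pi_S$. By \ref{F3}, the rank of $F_\emptyset$ is also $d$, and the $z_a$ span a copy of $\mathcal O_{K',S}^\times\otimes\FF_\ell$. Therefore
\begin{equation}\label{fixed}
\#\{a\mid\psi_a=1\}=\begin{cases}\#S,&\Delta=1,\\ \#S-1,&\Delta\neq1.\end{cases}
\end{equation}

\subsection*{Structures}

For a finite ordered set $T$, we adjoin free orbits of generators:
\[
F=F_T=F_\emptyset*\langle\sigma x_i\rangle,\qquad \Lambda_T=\Lambda_\emptyset*\langle\sigma x_i,\sigma\phi_i\rangle\qquad(\sigma\in\Delta,\ i\in T).
\]
Put $\cF=\cF_T=F\rtimes\Delta$. Normality, normal closures and $M^*$ refer to $\cF$. For $J\subseteq T$, let $\rho_J:\cF\ra\cF_J\subseteq\cF$ be the retraction that kills $x_i$ for $i\notin J$. Put
\[
\epsilon_i=\rho_{T\setminus i},\qquad P_i=\ker\epsilon_i,\qquad P_J=F\cap\bigcap_{j\in J}P_j,\qquad V=\ker\rho_\emptyset .
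\]
We pull back $\chi$ to $\cF$ along $\pi_\emptyset\rho_\emptyset$.

\begin{definition}
A \emph{structure} on $T$ is an equivariant retraction $\alpha:\Lambda_T\ra F_T$ with $\pi_\emptyset\rho_\emptyset\alpha=\iota$ on $\Lambda_\emptyset$. It is determined by its values on the \emph{variables} $z_a$ and $\phi_i$. Its \emph{relators} are $\alpha(r_v)$ and $r_i(\alpha)=(\alpha(\phi_i)*x_i)x_i^{-1}$. We call $\alpha$ \emph{admissible} if
\[
W(\alpha):=e_\chi\Big(\prod_{v\in S}\alpha(r_v)\prod_{i\in T}r_i(\alpha)\Big)=1 .
\]
Its \emph{restriction} to $J\subseteq T$ is $\alpha|_J=\rho_J\alpha|_{\Lambda_J}$. Note that $W(\alpha|_J)=\rho_JW(\alpha)$.
\end{definition}

Once the numbers $q_i=\chi(\alpha(\phi_i))$ are fixed, $W(\alpha)$ is the image under $\alpha$ of a fixed $\chi$-element $W\in\Lambda_T$. Let $I_\chi$ be the kernel of $\chi:\Z_\ell[[F]]\ra\Z_\ell$.

\begin{lemma}\label{fox}
For every structure $\alpha$, the Fox derivatives $\alpha(\partial W/\partial s)$ with $s\in\{z_a,\sigma\phi_i\}$ form a basis of $I_\chi$ as a right $\Z_\ell[[F]]$-module.
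\end{lemma}
\begin{proof}
Crossed homomorphisms to $\mu$ kill $r_v$ and $\phi_ix_i^{1/q_i}\phi_i^{-1}x_i^{-1}$, so the derivatives lie in $I_\chi$. This module is free on the elements $x-\chi(x)$, where $x$ runs over a basis of $F$. Modulo the maximal ideal, it is the Frattini quotient of $F$. It suffices to show that the derivatives form a basis there.

Their classes are read off from the quadratic term in the Magnus expansion of $W$ modulo $\ell$. For $s=\sigma\phi_i$, we get a unit multiple of $\sigma x_i$. On $H^1(\Lambda_\emptyset,\FF_\ell)=\bigoplus_wH^1(K'_w,\FF_\ell)$, the quadratic term is $\pm1/\#\Delta$ times the sum of the local pairings. This follows from (\ref{normalize}) and the description of the cup product by relations \cite[\S III.9]{NSW}. The dual basis vectors of the $z_a$ span a complement of $H^1(\Pi_S,\FF_\ell)$, and by \ref{F3} this complement pairs perfectly with $H^1(\Pi_S,\FF_\ell)$. So the derivatives for $s=z_a$ project to a basis of the Frattini quotient of $F_\emptyset$.
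\end{proof}

\begin{definition}
A \emph{system} $M$ consists of a normal subgroup $M_0$ and subgroups $M_0\subseteq M_i$ ($i\in T$), all contained in $\ker\chi$, such that $[u,x_i]\in M_0$ for all $u\in M_i$. Let $M^*$ be generated by $M_0^*$ and these commutators. The \emph{$M$-class} of $\alpha$ consists of the structures $\alpha'$ with $\alpha'(z_a)\in\alpha(z_a)M_0$ and $\alpha'(\phi_i)\in\alpha(\phi_i)M_i$.
\end{definition}

The group $M^*$ is normal. We identify a normal subgroup with the system all of whose members equal it. If $\alpha'$ lies in the $M$-class of $\alpha$ and $\alpha'(\phi_i)=\alpha(\phi_i)u_i$, then
\begin{equation}\label{change}
W(\alpha')\equiv W(\alpha)\prod_i[u_i,x_i]\mod M_0^* .
\end{equation}
Indeed, modulo $M_0^*$ the relators $\alpha(r_v)$ are unchanged, and $r_i(\alpha)$ is multiplied by $[u_i,x_i]$.

\begin{lemma}\label{key}
Let $M$ be a system with $\pi_\emptyset\rho_\emptyset(M_0)=1$. If $\alpha'$ is uniformly distributed in the $M$-class of $\alpha$, then $W(\alpha')$ is uniformly distributed on the $\chi$-elements of $W(\alpha)M^*$. In particular, the class contains an admissible structure if and only if $W(\alpha)\in M^*$.
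\end{lemma}
\begin{proof}
The product in (\ref{change}) defines a surjective homomorphism $\prod_iM_i\ra M^*/M_0^*$. So we may assume that $M$ is a normal subgroup. We work in a finite quotient of $\cF$ and use induction on its order.

There is nothing to prove if $M^*=1$. Otherwise, there is an abelian normal subgroup $A\subseteq M$ with $A^*\neq1$. If $M$ is abelian, take $A=M$. If not, supersolvability gives a normal $A$ that contains the center of $M$ with index $\ell$, and then $A^*\supseteq[M,A]\neq1$.

The maps congruent to a given $\alpha'$ modulo $A$ form a torsor under the equivariant crossed homomorphisms $\Lambda_T\ra A$ that vanish on $F$. Ignoring equivariance, Lemma \ref{fox} shows that restriction to $\langle W\rangle$ maps such crossed homomorphisms onto $Z^1(\langle W\rangle,I_\chi A)$. Taking $\Delta$-invariants is exact. So, on this torsor, the value at $W$ is uniformly distributed on the $\chi$-elements of a coset of $I_\chi A$. Since $|A^*/I_\chi A|_\chi=1$, these are all the $\chi$-elements of a coset of $A^*$. Now apply the induction hypothesis modulo $A^*$. The last claim follows by compactness.
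\end{proof}

\subsection*{Adding primes}

Let $T$ be a set of primes outside $S$ that split completely in $K'$, each with a chosen place of $\ol K$. A \emph{presentation} for $T$ consists of an admissible structure $\alpha$ and an equivariant map $\pi:F_T\ra\Pi_{S\cup T}$ with the following property. The map $\pi\alpha$ is the local map on each $F_v$, and it sends $(x_\p,\phi_\p)$ to $(\tau_\p,\varphi_\p)$, in each case up to conjugation by an element of $\ker(\Pi_{S\cup T}\ra\Pi_S)$. For $F_v$, this element must be fixed by $\Delta_v$.

Then $\pi$ is surjective. By \ref{F3}, it is a minimal presentation, and its kernel is the normal closure of the relators. Restricting to $J\subseteq T$ gives a presentation for $J$.

\begin{lemma}\label{extend}\leavevmode
\begin{enumerate}[label=\alph*)]
\item There is a presentation for $T=\emptyset$.
\item Let $(\pi,\alpha)$ be a presentation for $T$, let $\p$ be a further prime, and let $\phi\in F_T$ be any lift of $\varphi_\p\in\Pi_{S\cup T}$. There is a presentation $(\pi^+,\alpha^+)$ for $T\cup\{\p\}$ that restricts to $(\pi,\alpha)$ and satisfies $\epsilon_\p\alpha^+(\phi_\p)=\phi$.
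\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a pair satisfies all conditions except admissibility, and let $R$ be the kernel of $\pi$. An equivariant $\theta:R\ra\mu$ defines a Brauer class of $K$. By (\ref{tame}) and (\ref{normalize}), its local invariants are the values of $\theta$ on the relators. Reciprocity therefore gives $W(\alpha)\in R^*$. For a), choose any structure on $\emptyset$ and apply Lemma \ref{key} with $M=R$.

For b), lift the conjugating elements to $\Pi_{S\cup T\cup\p}$. This defines the desired map on $\Lambda_{T\cup\p}$, and we let $\pi^+$ be its restriction to $F^+=F_{T\cup\p}$. The map from $F^+$ to the fiber product of $F_T$ and $\Pi_{S\cup T\cup\p}$ over $\Pi_{S\cup T}$ is surjective. So there is an $\alpha^+$ with all required properties except admissibility. Put $R^+=\ker\pi^+$, $P=P_\p$ and $H=R^+\cap P$. Then $W(\alpha^+)\in(R^+)^*\cap P$.

We claim that $W(\alpha^+)\in H^*[P,R^+]$. Let $\theta:H\ra\mu$ be equivariant and trivial on $[P,R^+]$. Since $R^+/H=\ker\pi$ is free, $\theta$ extends to $R^+$. The extensions form a torsor under $\Hom(\ker\pi,\mu)$ on which $R^+$ and $P$ act trivially. By (\ref{vanish}), one of them is equivariant. Hence $\theta$ kills $W(\alpha^+)$, which proves the claim.

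The commutator $P\times R^+\ra H/H^*$ is bimultiplicative and equivariant. Its image is thus generated by the elements $[u,r]$ with $u\in P$ and $r$ a relator. If $r$ comes from $v\in S$, then $[\sigma u,r]\equiv[u,r]$ for $\sigma\in\Delta_v$, so we may take $u$ fixed by $\Delta_v$. Conjugating the values of $\alpha^+$ on one local factor by $u$ (and on its $\Delta$-translates accordingly) multiplies the relator $r$ by $[u,r]$. After such conjugations, we obtain an equivariant map $\alpha'$ with $\alpha'(W)\in H^*$.

The map $\kappa=\alpha'|_{F^+}$ is the identity modulo $P$ and modulo commutators, so it is an automorphism. Replace $(\pi^+,\alpha^+)$ by $(\pi^+\kappa,\kappa^{-1}\alpha')$, and apply Lemma \ref{key} with $M=\kappa^{-1}(H)$.
\end{proof}

From now on, we fix a presentation for $\emptyset$ and consider only structures that restrict to it.

\section{Random structures}\label{sec-random}

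We now assume $\#T=O(1)$. We will study the probability that a random admissible structure yields a given homomorphism, conditioned on some of its restrictions.

Fix $J\subseteq T$. Call a subgroup \emph{$J$-stable} if the $\epsilon_j$ with $j\in J$ map it into itself. Call an element \emph{homogeneous} if each of these $\epsilon_j$ fixes it or kills it. Its \emph{support} is the set of $j$ that kill it. Repeated use of $h=(h\epsilon_j(h)^{-1})\epsilon_j(h)$ shows that a $J$-stable group is generated by its homogeneous elements. On an abelian group on which the $\epsilon_j$ act, the projector $e_J=\prod_{j\in J}(1-\epsilon_j)$ fixes the homogeneous elements of support $J$ and kills the others. Applying this to the factors of the lower central series shows that $P_J$ lies in its $\#J$-th term.

\begin{lemma}\label{cross}
Let $H$ be a system of $J$-stable groups. Define the system $H^J$ by $H^J_0=H_0\cap P_J$ and $H^J_i=H_i\cap P_{J\setminus i}$. Then $H^*\cap P_J=(H^J)^*$.
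\end{lemma}
\begin{proof}
The inclusion $\supseteq$ and the case $J=\emptyset$ are clear. Put $V_J=\prod_{j\in J}P_j$, and consider the filtration
\[
Z_{-1}=H^*,\qquad Z_0=H_0^*,\qquad Z_1=[H_0,V_J],\qquad Z_{k+1}=[Z_k,V_J]\quad(k\geq1).
\]
Its intersection is trivial. So it suffices to show that $e_J(Z_k/Z_{k+1})$ lies in the image of $(H^J)^*\cap Z_k$.

For $k=-1$, the quotient is generated by the $[h,x_i]$ with $h\in H_i$ homogeneous. For $k\geq1$, it is generated by $\cF_{T\setminus J}$-conjugates of elements $[h,x_i]\in Z_k$ with $i\in J$ and $h\in H_0$ homogeneous. All these generators are homogeneous. If one has support $J$, then $h\in P_{J\setminus i}$, so it lies in $(H^J)^*$.

For $k=0$, note that $H_0/Z_1$ is the direct product of the abelian group $A=(H_0\cap V_J)/Z_1$ and the image of $H_0\cap F_{T\setminus J}$. The group $\cF$ acts on both through $\cF_{T\setminus J}$, which commutes with the $\epsilon_j$. Hence $e_J(Z_0/Z_1)=(e_JA)^*$, and $e_JA$ is the image of $H_0\cap P_J$.
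\end{proof}

Let $\cC$, $N$ and $\bar f$ be as in Section \ref{sec-brauer}. Assume that each $i\in T$ is assigned a type in $\cC$ with nontrivial $\ell$-part, and that each such type is assigned to $k_0+3$ indices. Fix an element $g_i$ in the $\ell$-part of the type of $i$. Fix local lifts $y_v$ of $\bar f$ for $v\in S$, and view them as one $\Delta$-invariant map $y:\Lambda_\emptyset\ra D$. Define $\omega:\cF\ra D$ by $\omega|_{F_\emptyset}=y|_{F_\emptyset}$, $\omega(x_i)=g_i$ and $\omega(\Delta)=1$. Then $\omega(V)=N$.

\begin{definition}
A \emph{solution} is an admissible structure $\alpha$ with $\omega\alpha|_{\Lambda_\emptyset}=y$ and $\omega(r_i(\alpha))=1$ for all $i\in T$.
\end{definition}

Let $Q$ be the system with $Q_0=V\cap\ker\omega$ and $Q_i=\{u\in V\mid[\omega(u),g_i]=1\}$. If a $V$-class contains solutions, then they are the admissible members of a single $Q$-class. Put
\[
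O_1=\{u\in F\mid\chi(u)\in1+n\Z_\ell,\ \omega\rho_J(u)=1\text{ for all }J\subseteq T\},\qquad O_2=[O_1,O_1]O_1^n .
\]
These subgroups are normal and $T$-stable, of index $O(1)$ and $e^{O(\#S)}$, respectively. An admissible structure that is congruent to a solution modulo $O_1$ is again a solution.

\subsection*{Conditional probabilities}

Let $M\subseteq V$ be a system and $\alpha$ admissible. Let $[\alpha]_M$ be the set of admissible members of the $M$-class of $\alpha$. Let $M'$ be a subsystem whose members are open in those of $M$, and let $[M:M']$ be the number of $M'$-classes in an $M$-class. By Lemma \ref{key}, the number of $M'$-classes that meet $[\alpha]_M$ is
\begin{equation}\label{index}
\ind(M,M')=[M:M']\big/|M^*/M'^*|_\chi .
\end{equation}
This does not depend on $\alpha$. Hence there is a unique probability measure $\nu_{M,\alpha}$ on $[\alpha]_M$ that gives these classes equal mass for every $M'$.

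For every subsystem $M'$, we have
\begin{equation}\label{tower}
\nu_{M,\alpha}=\int\nu_{M',\beta}\,d\nu_{M,\alpha}(\beta).
\end{equation}
This is clear if $M'$ is open. In general, use $M''=M'(M\cap O)$ for small open normal subgroups $O$. Modulo a fixed open normal subgroup, $\nu_{M'',\beta}$ and $\nu_{M',\beta}$ are the uniform measures on the images of $[\beta]_{M''}$ and $[\beta]_{M'}$. By compactness, these images agree once $O$ is small enough.

A \emph{complex} $\cK$ is a nonempty family of subsets of $T$ that is closed under taking subsets. Define a system $M^\cK$ by
\[
M_0^\cK=\bigcap_{J\in\cK}\ker\rho_J,\qquad M_i^\cK=V\cap\bigcap_{J\in\cK:\,i\in J}\ker\rho_J .
\]
Two structures lie in the same $M^\cK$-class if and only if they agree modulo $V$ and have the same restrictions to all $J\in\cK$. Let $\Psi_\cK(\alpha)$ be the $\nu_{M^\cK,\alpha}$-measure of the set of solutions. Then
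\begin{equation}\label{twovalues}
\Psi_\cK(\alpha)=\begin{cases}1/\ind(M^\cK,M^\cK\cap Q),&[\alpha]_{M^\cK}\text{ contains a solution},\\0,&\text{otherwise}.\end{cases}
\end{equation}
Let $\cK_0$ consist of all sets of size at most $k_0+1$. The members of $M^{\cK_0}$ are generated by homogeneous elements with support of size greater than $k_0$, and $\omega$ kills these. Hence $\Psi_{\cK_0}$ is the indicator function of the solutions. We will pass from $\cK_0$ to $\{\emptyset\}$ by removing one set at a time. This requires three ways of modifying a structure.

\subsection*{Modifications}

\begin{lemma}\label{push}
Let $I=J\sqcup\{t\}$, let $u\in F_J\cap P_J$, and let $\alpha$ be admissible. Let $\alpha_1$ arise from $\alpha$ by replacing $\alpha(\phi_t)$ with $\alpha(\phi_t)u$. There is an admissible $\alpha'\equiv\alpha_1\bmod P_t$ with the same restrictions as $\alpha$ to all sets not containing $I$. If $(O,e)$ is $(O_1,n)$ or $(O_2,n^2)$ and $u\in[O,O]O^e$, we can arrange that $\alpha'\equiv\alpha\bmod O$.
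\end{lemma}
\begin{proof}
Put $H=P_t$, or $H=P_t\cap O$ for the last claim. We first show that $u*x_t\equiv x_t\bmod H^*$. This is clear for $H=P_t$. In the other case, $x_t^e\in H$ and $\chi(O)\subseteq1+e\Z_\ell$. So for $\gamma\in O$, we can write $\gamma*x_t\equiv x_t\theta(\gamma)$ with $\theta(\gamma)\in H/H^*$. The map $\theta$ is a homomorphism, and $\theta^e=1$ because $\gamma*x_t^e\equiv x_t^e$. Hence $\theta(u)=1$.

It follows that $W(\alpha_1)\in H^*$. The restrictions to sets not containing $I$ are unchanged, so $W(\alpha_1)\in P_I$. By Lemmas \ref{cross} and \ref{key}, the $H^I$-class of $\alpha_1$ has an admissible member.
\end{proof}

Let $\cK$ contain all singletons. We say that two admissible structures lie in the same \emph{$\cK$-cell} if their restrictions to all $J\in\cK$ agree modulo $O_2$, and their numbers $q_i$ agree modulo $\chi(O_2)^{n^2}$. There are at most $e^{O(\#S^2)}$ cells.

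\begin{lemma}\label{cell}
If $\alpha$ and $\beta$ lie in the same $\cK$-cell, then $[\beta]_{M^\cK}$ contains a structure congruent to $\alpha$ modulo $O_2$. In particular, $\Psi_\cK$ is constant on $\cK$-cells.
\end{lemma}
\begin{proof}
By Lemma \ref{push} with $J=\emptyset$ and $O=O_2$, we may assume that $\alpha$ and $\beta$ have the same $q_i$. Put $H=O_2\cap\ker\chi$ and $M=M^\cK$.

The elements $u$ with $\rho_J(u)\in H$ for all $J\in\cK$ form a $T$-stable group. Each homogeneous element of it lies in $H$ or in $M_0$, so this group is $HM_0$. Likewise, using the sets $J$ that contain $i$, we get $HM_i$. Hence some structure $\alpha_1$ lies in both the $H$-class of $\alpha$ and the $M$-class of $\beta$. (Apply $e_{\psi_a}$ to the value at $z_a$.)

Now $W(\alpha_1)\in H^*\cap M_0$ is a product of homogeneous elements of $H^*$ with supports $I\notin\cK$. For such $I$, we have $H^I\subseteq H\cap M$. Lemma \ref{cross} gives $W(\alpha_1)\in(H\cap M)^*$, and Lemma \ref{key} applies.
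\end{proof}

For $I=J\sqcup\{t\}$, put $m(\alpha)=\rho_J\alpha(\phi_t)\in F_J$. In a presentation, this is a lift of the Frobenius element of the prime $t$ in $\Pi_{S\cup J}$. The next lemma shows that no other new information in $\alpha|_I$ matters.

\begin{lemma}\label{crossing}
Let $I=J\sqcup\{t\}$ have size $k\leq k_0+1$. Let $\alpha$ be a solution. Let $\beta$ be an admissible structure on $I$ with $m(\beta)=m(\alpha)$ that agrees with $\alpha$ on all proper subsets of $I$. There is a solution $\alpha'\equiv\alpha\bmod V$ with $\alpha'|_I=\beta$ that agrees with $\alpha$ on all other sets of size at most $k$.
\end{lemma}
\begin{proof}
Choose distinct $t',t''\notin I$ with the same type as $t$. By (\ref{generate}), we have $\omega(F_{T\setminus J})=D$. So there are $x'\in P_{t'}\cap F_{T\setminus J}$ and $x''\in P_{t''}\cap F_{T\setminus J}$ with $\omega(x')=\omega(x'')=g_t$. Let $A$ and $A'$ be the normal closures of $a=x_tx'^{-1}$ and $a'=x_tx''^{-1}$. They are $J$-stable and lie in $Q_0$. The map $\rho_I$ sends each of them onto the free group $P=P_t\cap F_I$. Put $Z=[A,A']$, and define a system $H\subseteq Q$ of $J$-stable groups by
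\begin{gather*}
H_0=H_j=AA'\cap\bigcap_{i\notin J}\ker\rho_{J\cup i}\quad(j\in J),\\
H_t=AA'\langle x_t\rangle\cap\ker\rho_I,\qquad H_i=AA'\cap\ker\rho_{J\cup i}\quad(i\notin I).
\end{gather*}

\emph{Step 1: We have $Z\cap\ker\rho_I\subseteq H^*$.} Work modulo $H^*$. Then a normal subgroup contained in $H_i$ commutes with $P_i$. Thus $A'$ commutes with $P_{t'}$, the group $A$ commutes with $P_{t''}$, and $AA'\cap\ker\rho_I$ commutes with $P_t$. Also, $x''\in H_t$ commutes with $x_t$.

As $A\subseteq P_tP_{t'}$ and $A'\subseteq P_tP_{t''}$, the commutator of $u\in A$ and $u'\in A'$ depends only on $p=\rho_I(u)$ and $p'=\rho_I(u')$. Denote it by $\{p,p'\}$. This pairing is equivariant and satisfies
\begin{equation}\label{wedge}
\{pp_1,p'\}=\{{}^pp_1,{}^pp'\}\{p,p'\},\qquad\{p',pp_1\}=\{p',p\}\{{}^pp',{}^pp_1\},
\end{equation}
where ${}^pp_1=pp_1p^{-1}$. If $u$ and $u'$ both lift $p$, then
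\[
\{x_t,p\}=[a,u']=[x_t,u']=[x_t,u]=[u,a']^{-1}=\{p,x_t\}^{-1}.
\]
Moreover, $\{x_t,x_t\}=[x_t,a']=1$. Consider the elements $p_0$ such that $\{p_0,p_0\}=1$ and $\{p_0,p\}\{p,p_0\}=1$ for all $p$. They form a closed set that contains $x_t$ and is stable under conjugation by $\cF_I$. By (\ref{wedge}), it is stable under products. Hence it is all of $P$.

For a group $\bar P$, the exterior square $\bar P\wedge\bar P$ is generated by symbols $\{p,p'\}$ subject to (\ref{wedge}) and $\{p,p\}=1$. By Miller's theorem \cite{Miller,BL}, the kernel of the commutator map $\bar P\wedge\bar P\ra\bar P$ is naturally $H_2(\bar P,\Z)$. Let $\bar P$ run over the finite quotients of $P$. Our continuous pairing gives a surjection from $\varprojlim\bar P\wedge\bar P$ onto the image of $Z$. Its composite with $\rho_I$ has kernel $\varprojlim H_2(\bar P,\Z)$, which vanishes because $P$ is free. This proves the claim.

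\emph{Step 2: Comparing $\alpha|_I$ and $\beta$.} For each variable $s$ of $I$, write $\beta(s)=\alpha|_I(s)\delta_s$. The hypotheses give $\delta_s\in P$. They also give $\delta_s\in P_j$ for $j\in J$, unless $s=\phi_j$.

The abelianization of $P$ is a free $\Z_\ell[[F_J]]$-module. The difference of $\beta$ and $\alpha|_I$ is a crossed homomorphism to this module that vanishes on $F_I$ and on $W$. The derivatives of $W$ with respect to the $\sigma\phi_t$ act as zero. The other derivatives are right linearly independent, by Lemma \ref{fox} for $\alpha|_J$. Hence $\delta_s\in[P,P]=\rho_I(Z)$ for all $s\neq\phi_t$.

\emph{Step 3: Constructing $\alpha'$.} Lift $\delta_s$ along $\rho_I$ to $\tilde\delta_s\in Z$ if $s\neq\phi_t$, and to $\tilde\delta_s\in A'$ if $s=\phi_t$. Applying the maps $h\mapsto h\epsilon_j(h)^{-1}$, we may assume that $\tilde\delta_s\in P_j$ for $j\in J$, unless $s=\phi_j$. Define $\alpha_1$ by $\alpha_1(s)=\alpha(s)\tilde\delta_s$, followed by $e_{\psi_a}$ if $s=z_a$, and leave $\alpha(\phi_i)$ unchanged for $i\notin I$.

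Then $\alpha_1\equiv\alpha\bmod Q_0$ and $\alpha_1|_I=\beta$. The restrictions to sets not containing $J$ are unchanged. So are the restrictions to $J\cup\{i\}$ for $i\notin I$, since $\rho_{J\cup i}$ kills $A$ or $A'$. In particular, $W(\alpha_1)\in P_J\cap\ker\rho_I$.

Modulo $Z$, only the value at $\phi_t$ has changed. As $P_t\subseteq AP_{t'}$, we get $W(\alpha_1)\in Z[A',P_t]\subseteq ZH^*$. Since $\rho_I$ kills $H^*$, Step 1 and Lemma \ref{cross} give $W(\alpha_1)\in H^*\cap P_J=(H^J)^*$. By Lemma~\ref{key}, the $H^J$-class of $\alpha_1$ has an admissible member $\alpha'$. It is a solution because $H\subseteq Q$. Finally, a set of size at most $k$ either does not contain $J$ or lies in some $J\cup\{i\}$. So $\alpha'$ and $\alpha_1$ agree on all such sets.
\end{proof}

\begin{corollary}\label{step}
Let $\cK\subseteq\cK_0$, let $I=J\sqcup\{t\}$ be a member of $\cK$ of largest size, and put $\cK'=\cK\setminus\{I\}$.
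\begin{enumerate}[label=\alph*)]
\item If $J=\emptyset$, then $\Psi_\cK=\Psi_{\cK'}$.
\item Otherwise, for each $\cK'$-cell there is a function $g:F_J/(O_2\cap F_J)\ra[0,1]$ such that, on this cell,
\[
\Psi_\cK(\alpha)=g(m(\alpha))\qquad\text{and}\qquad\Psi_{\cK'}(\alpha)=\int_{F_J\cap P_J}g(m(\alpha)u)\,du .
\]
\end{enumerate}
\end{corollary}
\begin{proof}
In a), Lemma \ref{crossing} and (\ref{twovalues}) show that $\Psi_\cK$ is constant on $[\alpha]_{M^{\cK'}}$. Now use (\ref{tower}).

In b), let $\alpha,\beta$ lie in the cell, with $m(\alpha)\equiv m(\beta)\bmod O_2$ and $\Psi_\cK(\alpha)\neq0$. We may assume that $\alpha$ is a solution. By Lemma \ref{cell}, we may assume that $\alpha\in[\beta]_{M^{\cK'}}$. Then $m(\beta)=m(\alpha)u$ with $u\in F_J\cap P_J\cap O_2$. By Lemma \ref{push} with $O=O_1$, we may assume that $u=1$. Lemma \ref{crossing} now gives $\Psi_\cK(\beta)\neq0$. With (\ref{twovalues}), this proves that $g$ exists.

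By Lemma \ref{push}, the image of $[\alpha]_{M^{\cK'}}$ under $m$ is the coset $m(\alpha)(F_J\cap P_J)$. The fibers of $m$ modulo $O_2$ are classes of an open subsystem, so they have equal mass. The second formula therefore follows from (\ref{tower}).
\end{proof}

It remains to compute $\Psi_{\{\emptyset\}}$. Put $E=\cF/Q_0=\cF_\emptyset\times_{D/N}D$, and let $w_\ell$ be the $\ell$-part of $w(\bar f)$.

\begin{lemma}\label{base}
There are numbers $(b,y)\in\mu$, independent of $\alpha$, such that
\[
\Psi_{\{\emptyset\}}(\alpha)=\frac{w_\ell}{\#N^{\#S+\#T}}\sum_{b\in H^2(E,\mu)}(b,y)\prod_{i\in T}\sum_{h_i}\langle h_i,g_i\rangle_b .
\]
Here $h_i$ runs over the elements of $E$ above $\rho_\emptyset\alpha(\phi_i)$ with $h_i*g_i=g_i$. If $b$ comes from $\cB_S$, then $(b,y)=\prod_{v\in S}(b,y_v)_v$.
\end{lemma}
\begin{proof}
Each tuple $(h_i)$ determines, together with $y$, one $Q_0$-class in the $V$-class of $\alpha$. The solutions are the admissible members of these classes. Let $\alpha'$ lie in one of them, so that $W(\alpha')\in Q_0\cap V^*$. By (\ref{index}), the class has mass $|V^*/Q_0^*|_\chi/[V:Q_0]$ if $W(\alpha')\in Q_0^*$, and mass $0$ otherwise.

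The restrictions to $V$ of the crossed homomorphisms $\cF\ra\mu$ are exactly the equivariant homomorphisms. The five-term sequence therefore shows that $H^2(E,\mu)$ is dual to $(Q_0\cap V^*)/Q_0^*$. Hence the mass is
\[
\frac{|\omega(V^*)|_\chi}{[V:Q_0]}\sum_bb(W(\alpha')).
\]
If $\Delta=1$, then $|\omega(V^*)|_\chi=w_\ell$. Otherwise, $|\omega(V^*)|_\chi=1$ and $w_\ell=\#N$. In both cases, (\ref{fixed}) shows that the fraction is $w_\ell/\#N^{\#S+\#T}$.

In the extension defined by $b$, the relator $r_i(\alpha')$ maps to $\langle h_i,g_i\rangle_b$. So $b(W(\alpha'))$ is the product of these symbols and the image $(b,y)$ of $e_\chi(\prod_v\alpha'(r_v))$. This image depends only on $\alpha'|_{\Lambda_\emptyset}$ modulo $Q_0$, which is prescribed. The last claim follows from (\ref{normalize}).
\end{proof}

\section{Boxes of primes}\label{sec-box}

We return to the full groups $D$ and $N$. Let $\cC\neq\emptyset$, $S$ and $\bar f$ be as in Section \ref{sec-brauer}, and let $\Omega_v$ be closed under conjugation for each $v\in S$. Put $r=(k_0+3)\#\cC$, and let $c(1),\dots,c(r)$ list each type in $\cC$ exactly $k_0+3$ times. Let $\cP_1,\dots,\cP_r$ be disjoint finite sets of primes outside $S$, where the primes in $\cP_t$ are suitable for $c(t)$.

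For $\mathbf p\in\prod_t\cP_t$, let $n(\mathbf p)$ be the number of lifts $f:\Gamma_{S\cup\mathbf p}\ra D$ of $\bar f$ that lie in $\Omega_v$ for $v\in S$ and have type $c(t)$ at $\p_t$. For an Artin character $\psi$, we put $\psi(\p)=\psi(\varphi_\p)$ at unramified primes and $\psi(\p)=0$ otherwise.

\begin{theorem}\label{box}
There is a constant $B$ with the following property. Let $0<\eta<1$ and $Y_t\geq\max(\#\cP_t,1/\eta)$. Assume that $|\sum_{\p\in\cP_t}\psi(\p)|\leq\eta Y_t$ for all $t$ and all irreducible characters $\psi$ of level $B$ whose ramified primes outside $S$ lie in $\bigcup_j\cP_j$ and number between $1$ and $2r$. Then
\[
\sum_{\mathbf p}n(\mathbf p)=w(\bar f)\sum_{b\in\cB_S}\prod_{v\in S}a_b(\Omega_v)\prod_{t=1}^r\sum_{\p\in\cP_t}a_{b,c(t)}(\p)+O\big(e^{O(\#S^2)}\eta^{2^{-r}}Y_1\cdots Y_r\big).
\]
\end{theorem}
\begin{proof}
\emph{Step 1: Choosing presentations.} For $\ell\mid n$, let $T_\ell$ be the set of $t$ such that $c(t)$ has nontrivial $\ell$-part. We build a random presentation for $\bigcup_{t\in T_\ell}\cP_t$ by Lemma \ref{extend}. We add first the primes of $\cP_1$, then those of $\cP_2$, and so on. For each new prime $\p$, choose a uniformly random place of $\ol K$ above it, the same for all $\ell$. Then choose the lifts $\phi$ of $\varphi_\p$ uniformly, and independently for different $\ell$. Only the distribution of these lifts in fixed finite quotients will matter. So we may choose from finite lists of representatives, and no question of measurability arises.

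By restriction, each tuple $\mathbf p$ gives an admissible structure $\alpha^\ell_{\mathbf p}$ on $T_\ell$. Its restriction to $J$ depends only on the primes $\p_j$ with $j\in J$. A homomorphism to $D_\ell$ is determined by its composite $\omega$ with $\pi$, and $\ker\pi$ is the normal closure of the relators. Therefore
\[
n(\mathbf p)=\sum_{y,\,(g_t)}\ \prod_{\ell\mid n}\Psi^\ell_{\cK_0}(\alpha^\ell_{\mathbf p}).
\]
Here $g_t$ runs over $c(t)$, and $y$ runs over the $e^{O(\#S)}$ tuples of local lifts allowed by the $\Omega_v$. The conjugations in the definition of a presentation do not affect these conditions. Neither does the dependence on $\ell$ of the places above $S$. We view complexes as families of subsets of $\{1,\dots,r\}$, and keep only the subsets of $T_\ell$ when forming $\Psi^\ell$.

\emph{Step 2: Removing one set.} Fix $y$ and $(g_t)$. Let $\cK$, $\cK'$ and $I=J\sqcup\{t\}$ be as in Corollary \ref{step}, with $t=\max I$. We claim that the expected value of
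\begin{equation}\label{difference}
\sum_{\mathbf p}\Big(\prod_\ell\Psi^\ell_\cK(\alpha^\ell_{\mathbf p})-\prod_\ell\Psi^\ell_{\cK'}(\alpha^\ell_{\mathbf p})\Big)
\end{equation}
is within the stated error. By Corollary \ref{step} a), we may assume that $J\neq\emptyset$.

Fix the primes $\p_i$ with $i\notin I$, and fix a $\cK'$-cell for each $\ell$. The condition that the $\alpha^\ell_{\mathbf p}$ lie in these cells has an indicator function of the form $\prod_{i\in I}h_i$, where $h_i$ takes values in $\{0,1\}$ and does not depend on $\p_i$. Put $\mathbf F=\prod_\ell\cF^\ell_J$ and $\mathbf P=\prod_\ell(F^\ell_J\cap P^\ell_J)$, with the products over those $\ell$ for which $I\subseteq T_\ell$. Let $m(\mathbf p)\in\mathbf F$ have the components $m(\alpha^\ell_{\mathbf p})$.

By Lemma \ref{cell} and Corollary \ref{step}, the summand in (\ref{difference}) is, on our cells, a fixed bounded function of $m(\mathbf p)$. This function factors through a quotient of $\mathbf F$ of order $e^{O(\#S)}$, and it has mean zero on each coset of $\mathbf P$. The quotient has an abelian normal subgroup of bounded index and bounded exponent, coming from $O_1/O_2$. So its irreducible representations have images of bounded order. By Fourier inversion, it suffices to show that
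\[
\Sigma=\frac1{\prod_{i\in I}Y_i}\sum_{(\p_i)_{i\in I}}\xi(m(\mathbf p))\prod_{i\in I}h_i
\]
has expected absolute value $O(\eta^{2^{-r}})$. Here $\xi$ is a matrix coefficient, with $|\xi|\leq1$, of such a representation without $\mathbf P$-invariants.

We apply the Cauchy--Schwarz inequality once for each $j\in J$, removing $h_j$ and doubling the variable $\p_j$. As $h_t$ does not depend on $\p_t$, we get
\[
|\Sigma|^{2^{\#J}}\leq\frac1{\prod_{j\in J}Y_j^2}\sum_{(\p_j^0,\p_j^1)_{j\in J}}\bigg|\frac1{Y_t}\sum_{\p\in\cP_t}\Xi(\phi^{(\p)})\bigg| .
\]
Here $\phi^{(\p)}$ is the lift chosen for $\p$, projected to the groups belonging to the primes $\p_j^0,\p_j^1$. The function $\Xi$ is the product, over $e\in\{0,1\}^J$, of $\xi\circ\rho_{\{\p_j^{e_j}\mid j\in J\}}$ or its complex conjugate. The terms with $\p_j^0=\p_j^1$ for some $j$ contribute $O(\eta)$.

Consider any other term. The copy of $\mathbf P$ belonging to $e=0$ is killed by the projections for all $e\neq0$. So $\Xi$ has mean zero on its cosets. Hence $\Xi$ also has mean zero on the cosets of the larger group $\prod_\ell P^\ell_{\mathfrak q}$, where $\mathfrak q=\p_j^0$ for some $j\in J$.

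Condition on all choices made before $\cP_t$. The $\phi^{(\p)}$ are then independent, so $\sum_\p\Xi(\phi^{(\p)})$ has standard deviation at most $Y_t^{1/2}\leq\eta^{1/2}Y_t$. The expected value of $\Xi(\phi^{(\p)})$ is $\Xi^\natural(\varphi_\p)$. Here $\Xi^\natural$ is obtained by averaging $\Xi$ over the kernels of the presentations, pulling back to $\Gamma_K$, and averaging over conjugates. This class function is a linear combination, with bounded coefficients, of $O(1)$ irreducible characters of level $O(1)$. They are unramified outside $S$ and the primes $\p_j^0,\p_j^1$.

The normal subgroup of $\Gamma_K$ generated by inertia at $\mathfrak q$ maps onto $\prod_\ell\pi(P^\ell_{\mathfrak q})$, since the factors have coprime orders. So $\Xi^\natural$ has mean zero on its cosets. This means that every character that occurs is ramified at $\mathfrak q$. The hypothesis gives $\sum_\p\Xi^\natural(\varphi_\p)\ll\eta Y_t$. Thus $|\Sigma|^{2^{\#J}}$ has expected value $O(\eta^{1/2})$, and the claim follows because $\#J<r$.

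\emph{Step 3: The main term.} After $O(1)$ applications of Step 2, we reach the complex $\{\emptyset\}$ and use Lemma \ref{base}. Let $R=\ker\pi_\emptyset$. For fixed $\mathbf p$ and given places, the elements $\rho_\emptyset\alpha^\ell_{\mathbf p}(\phi_t)$ are independent and uniformly distributed on cosets of $R$. Averaging removes all $b$ with $\langle R,g_t\rangle_b\neq1$ for some $t$. The $g_t$ normally generate $N$, so by Lemma \ref{descent} exactly the classes in $\cB_S$ remain. Finally, we multiply over $\ell$ and sum over $y$ and $(g_t)$. By (\ref{tame}), this gives the main term.
\end{proof}

\section{Character sums}\label{sec-char}

In this section, the constants (including $\varepsilon>0$ and $C'$) may depend on a level $B$. For an Artin character $\psi$, let $Q(\psi)$ be the product of the norms of its ramified primes. Let $Q\geq16$.

\begin{lemma}\label{analytic}\leavevmode
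\begin{enumerate}[label=\alph*)]
\item Let $\psi_1,\dots,\psi_k$ ($k\leq n$) be characters of level $B$, each containing the trivial character at most once. Let $S$ contain their ramified primes, with $\prod_{\p\in S}\Nm(\p)\leq Q$, and let $x_j\geq1$. The sum of $\prod_j\prod_{\p\mid\fa_j}\psi_j(\p)$ over pairwise coprime squarefree ideals $\fa_j$ prime to $S$ with $\Nm(\fa_j)\leq x_j$ is
\[
x_1\cdots x_k\bigg(\lim_{s\ra1^+}(s-1)^k\prod_{\p\notin S}\Big(1+\sum_j\frac{\psi_j(\p)}{\Nm(\p)^s}\Big)+O\big(Q^{O(1)}(\min_jx_j)^{-\varepsilon}\big)\bigg).
\]
The limit vanishes unless every $\psi_j$ contains the trivial character.
\item If $\psi\neq1$ is irreducible of level $B$ and $Q(\psi)\leq Q$, then $\Re\sum_{\Nm(\p)\leq x}\psi(\p)/\Nm(\p)\leq O(\log\log Q)$.
\item Let $0<\eta<1$ and $y\geq3$, and let $k$ be a positive integer with $y^k\geq Q^{C'}$ and $y\geq(C'k/\eta)^{C'}$. The number of irreducible $\psi$ of level $B$ with $Q(\psi)\leq Q$ and $|\sum_{\Nm(\p)\leq y}\psi(\p)|>\eta y$ is at most $(C'k/\eta^2)^k(k\log y)^B$.
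\end{enumerate}
\end{lemma}
\begin{proof}
Supersolvable groups are monomial. So an Artin $L$-function of bounded level is a product of $O(1)$ Hecke $L$-functions of bounded degree and conductor $Q^{O(1)}$. Suppose it has at most a simple pole. By the convexity bound \cite{Rad} and Perron's formula, its coefficients up to $x$ sum to $x$ times the residue, plus $O(Q^{O(1)}x^{1-\varepsilon})$.

The Dirichlet series in a) is $\prod_jL(s_j,\psi_j)$ times a series that converges absolutely for $\Re(s_j)\geq3/4$, with absolute sum $Q^{O(1)}$. So a) follows by convolution. In b), the left-hand side is $\log|L(1+1/\log x,\psi)|+O(\log\log Q)$ for $x\geq3$, and convexity gives $L(\sigma,\psi)\ll(\log Q)^{O(1)}$ for $\sigma>1$.

For c), suppose there are $M$ such characters. Put $\psi(\p)=0$ for $\Nm(\p)\leq4B^2$, and extend $\psi$ completely multiplicatively to ideals. As in a), the sum of $\psi(\fa)\ol{\psi'(\fa)}$ over $\Nm(\fa)\leq x$ is $O(Q^{O(1)}x^{1-\varepsilon})$ if $\psi\neq\psi'$. It is $O(x(\log x)^B)$ if $\psi=\psi'$, since $|\psi(\p)|^2\leq B$. Let $v(\fa)$ be the number of ways to write $\fa$ as an ordered product of $k$ primes of norm at most $y$. For suitable $|u_\psi|=1$, we have
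\[
M(\eta y/2)^k\leq\sum_{\fa}v(\fa)\sum_\psi u_\psi\psi(\fa).
\]
Since $\sum_\fa v(\fa)^2\leq O(ky)^k$, the Cauchy--Schwarz inequality gives
\[
M^2\leq O(k/\eta^2)^k\big(M(k\log y)^B+M^2Q^{O(1)}y^{-k\varepsilon}\big).
\]
If $C'$ is large, the second term contributes at most $M^2/2$.
\end{proof}

We also need a standard upper bound. (See \cite[Theorem III.3.5]{Ten}; the proof for ideals is the same.) If $0\leq g(\p)\leq O(1)$, then
\begin{equation}\label{upper}
\sum_{\substack{\fa\text{ squarefree}\\ \Nm(\fa)\leq x}}\ \prod_{\p\mid\fa}g(\p)\ll\frac x{\log x}\exp\bigg(\sum_{\Nm(\p)\leq x}\frac{g(\p)}{\Nm(\p)}\bigg).
\end{equation}

\section{Nilpotent groups}\label{sec-proof}

We now prove Theorem \ref{general}. Put $\mathbf X=\prod_{c\in\cC_0}X_c$, $A(X)=\cN(X)/\mathbf X$ and $\lambda_c=\log\log X_c$. We first show that $A(X)$ hardly depends on the largest of the $X_c$.

\begin{lemma}\label{scale}
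There is a constant $C_1\geq2$ with the following property. Let $\lambda$ be large, $\vartheta\geq8\log\lambda$ and $\emptyset\neq\cC\subseteq\cC_0$. Assume that $C_1\vartheta\leq\lambda_c\leq\lambda$ for $c\in\cC$, and that $\lambda_c\leq\vartheta$ for $c\in\cC_0\setminus\cC$. Then
\[
A(X)=A_\cC+O(e^{-\vartheta}),
\]
where $A_\cC$ depends only on $\cC$ and on the $X_c$ with $c\notin\cC$. Moreover, $A_{\cC_0}$ is the constant (\ref{constant}).
\end{lemma}
\begin{proof}
Put $Y=\exp(e^\vartheta)$, $\kappa=e^{-\lambda^3}$ and $\eta=e^{-\lambda^5}$. Call a prime \emph{large} if its norm exceeds $Y$, and \emph{small} otherwise. Cover the range from $Y$ to $2\exp(e^\lambda)$ by $O(e^\lambda/\kappa)$ intervals $(Y(1+\kappa)^j,Y(1+\kappa)^{j+1}]$.

A \emph{configuration} $\fa=(\fa_c)_{c\in\cC_0}$ is a tuple of pairwise coprime squarefree ideals prime to $S_0$, where the primes dividing $\fa_c$ are suitable for $c$. All sums below are over configurations with $\Nm(\fa_c)\leq X_c$. For $\p\mid\fa_c$, let $\Omega_\p$ be the set of local homomorphisms of type $c$. We have $\cN(X)=\sum_\fa n(\fa)$, where $n(\fa)$ counts the surjections with $\fa_c(f)=\fa_c$.

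For $\cC'\subseteq\cC$, we use Section \ref{sec-brauer} with the group $N$ generated by $\cC'$. Let $S'$ consist of $S_0$, the small primes of $\fa$, and the primes dividing $\fa_c$ for $c\notin\cC'$. Define
\[
n_{\cC'}(\fa)=\sum_{\bar f}w(\bar f)\sum_{b\in\cB_{S'}}\ \prod_{v\in S_0\text{ or }v\mid\fa}a_b(\Omega_v),
\]
where $\bar f$ runs over the surjections to $D/N$ that are unramified outside $S_0$ and the $\fa_c$ with $c\notin\cC'$. Note that $n_\emptyset=n$. Let $\cC(\fa)\subseteq\cC$ be the set of $c$ such that $\fa_c$ has at least $k_0+3$ large prime factors.

\emph{Step 1: Discarding configurations.} Call a quantity negligible if it is $O(e^{-\lambda}\mathbf X)$. If $\fa$ has $k$ prime factors, then $n(\fa)$ is at most $e^{O(k+1)}$, because $\Pi_S$ has $O(\#S)$ generators. The same bound holds for the sum of the absolute values of the terms of $n_{\cC'}(\fa)$. Any such weight has total sum at most $e^{O(\lambda)}\mathbf X$.

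Fix a sufficiently large level $B$. Call an irreducible character of level $B$ \emph{bad} if $|\sum_{\Nm(\p)\leq y}\psi(\p)|>\eta y$ for an endpoint $y$ of one of our intervals. Call a large prime \emph{exceptional} if it is a ramified prime of largest norm of a bad character with at most $2\lambda^2$ ramified primes. For $Y\leq x\leq3\exp(e^\lambda)$, apply Lemma \ref{analytic} c) with $Q=x^{2\lambda^2}$ and $k=\lceil C'\log Q/\log y\rceil$. As $\log Y\geq\lambda^8$, the number of exceptional primes of norm at most $x$ is at most
\[
\exp\big(O(\lambda^7\log x/\log Y)\big)\leq x^{1/2}.
\]

Call a configuration \emph{regular} if it has at most $\lambda^2$ primes, none of them is exceptional, and no two large ones have norms in the same interval. The failures of these three conditions contribute at most $e^{O(\lambda)}\mathbf X$ times $2^{-\lambda^2}$, $Y^{-1/2}$ and $\kappa$, respectively. By the Cauchy--Schwarz inequality, the configurations with $\Nm(\fa_c)>X_c(1+\kappa)^{-k_0-3}$ for some $c\in\cC$ contribute at most $e^{O(\lambda)}\kappa^{1/2}\mathbf X$. All of this is negligible.

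\emph{Step 2: The sum $\sum_\fa\big(n(\fa)-n_{\cC(\fa)}(\fa)\big)$ is negligible.} Let $\fa$ be regular with $\cC'=\cC(\fa)\neq\emptyset$. For each $c\in\cC'$, let each of the $k_0+3$ largest primes of $\fa_c$ vary over the suitable non-exceptional primes in its interval. This partitions the regular configurations with $\cC(\fa)\neq\emptyset$ into boxes $\prod_t\cP_t$. By Step 1, we only need the boxes that lie entirely in the region $\Nm(\fa_c)\leq X_c$.

For one such box, let $S$ consist of $S_0$ and the primes that do not vary. Let $Y_t$ be $[K:\Q]$ times the upper endpoint of the $t$-th interval. By (\ref{generate}), a homomorphism $f$ with a configuration in the box is surjective if and only if its reduction $\bar f$ is.

Consider an irreducible character of level $B$ that is ramified only in $S$ and at no more than $2r$ primes of $\bigcup_t\cP_t$. Suppose that it is ramified at some large prime. Then it is not bad, since none of these primes is exceptional. Suitability can be detected by twisting with characters of $U_n$, and removing the exceptional primes changes a sum by $O(Y_t^{1/2})$. Our choice of $B$ thus ensures that the characters in Theorem \ref{box} have sum $O(\eta Y_t)$ over $\cP_t$. So the theorem applies. By Lemma \ref{artin} c), the same reasoning shows that each $b\in\cB_S\setminus\cB_{S'}$ contributes at most $e^{O(\lambda^2)}\eta\prod_tY_t$.

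Hence the box contributes at most $e^{O(\lambda^4)}\eta^{2^{-r}}\prod_tY_t$ to our sum. There are $e^{O(\lambda^3)}$ choices of the intervals, and $O(\mathbf X/\prod_tY_t)$ boxes for each choice. This proves the claim.

\emph{Step 3: Types with few large primes.} Let $\cC'\subseteq\cC$ and $c_0\in\cC$. We claim that
\begin{equation}\label{scarce}
\sum_{\substack{\fa\text{ regular}\\ \cC(\fa)\subseteq\cC'\setminus\{c_0\}}}|n_{\cC'}(\fa)|\ll e^{O(\vartheta)-\lambda_{c_0}/2}\,\mathbf X .
\end{equation}
Let $\fa$ occur in this sum and have $k$ small primes. The types outside $\cC'$ have $O(1)$ large primes. So the term for $\bar f$ is at most $e^{O(k+1)}$ times the product of $a_{0,c}(\p)$ over $c\in\cC'$ and the large $\p\mid\fa_c$.

Fix the $\fa_c$ with $c\notin\cC'$, and fix $\bar f$. For $c\in\cC'$, the representation $\varrho_{0,c}$ contains the trivial one exactly once. Let $\psi$ be another constituent. If $\psi$ is ramified at a large prime, then it is not bad, and summing over the intervals gives $\sum_{Y<\Nm(\p)\leq X_c}\psi(\p)/\Nm(\p)=O(1)$. Otherwise, Lemma \ref{analytic} b) applies with $Q=Y^{2\lambda^2}$. Since $\sum_{\p\text{ small}}1/\Nm(\p)=O(\vartheta)$, we obtain
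\[
\sum_{Y<\Nm(\p)\leq X_c}\frac{a_{0,c}(\p)}{\Nm(\p)}\leq\lambda_c+O(\vartheta),
\]
where the primes ramified in $\bar f$ are omitted.

At the cost of a bounded factor, we can insert a weight $1/2$ for each large prime of $\fa_{c_0}$. Now use (\ref{upper}) to sum over the $\fa_c$ with $c\in\cC'$. Then sum over $\bar f$; the number of choices is at most exponential in the number of small primes of the remaining $\fa_c$. Finally, use (\ref{upper}) for the remaining $\fa_c$. This gives (\ref{scarce}).

Choose $C_1$ so large that (\ref{scarce}) is $O(e^{-\vartheta}\mathbf X)$. Together with Steps 1 and 2, we get
\[
\cN(X)=\sum_\fa n_\cC(\fa)+O(e^{-\vartheta}\mathbf X).
\]

\emph{Step 4: Evaluating the sum.} Fix the $\fa_c$ with $c\notin\cC$, let $S_1$ consist of $S_0$ and their primes, and fix $\bar f$. For a class $b$, let $T(b)$ be the set of primes outside $S_1$ at which it is ramified. Then $b$ occurs in $n_\cC(\fa)$ if and only if $T(b)$ consists of small primes of $\fa$. By Step 1, we may omit the classes with $\#T(b)>\lambda^2$.

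Fix $b$, and fix the types of the primes in $T(b)$. Altogether, we have made one of $Y^{O(\lambda^2)}$ choices. The sum over the rest of $\fa$ is evaluated by Lemma \ref{analytic} a), applied to the $\varrho_{b,c}$ and the set $S_1\cup T(b)$. The errors add up to at most $Y^{O(\lambda^2)}(\min_{c\in\cC}X_c)^{-\varepsilon}\mathbf X$, which is negligible.

By Lemma \ref{artin}, the main term vanishes unless $b\in\cB^{\mathrm{nr}}$. In that case, $T(b)=\emptyset$ and $a_{b,c}=a_{0,c}$. So for fixed $(\fa_c)_{c\notin\cC}$, the main terms add up to $\prod_{c\in\cC}X_c$ times the constant (\ref{constant}), formed with $S_1$ and $\cC$ in place of $S_0$ and $\cC_0$. Summing these constants and dividing by $\prod_{c\notin\cC}X_c$ gives $A_\cC$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\lambda=\max_c\lambda_c$ and $\lambda_0=\min_c\lambda_c$. As $\cN$ is monotonic, we may assume that $\lambda_0$ is large. If $\lambda_0\geq8C_1\log\lambda$, then Lemma \ref{scale} with $\cC=\cC_0$ and $\vartheta=\lambda_0/C_1$ gives $A(X)=C+O(e^{-\lambda_0/C_1})$.

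Otherwise, choose $\vartheta=8C_1^j\log\lambda$ with $1\leq j\leq\#\cC_0+1$ such that no $\lambda_c$ lies in $(\vartheta,C_1\vartheta)$. Replace each $\lambda_c>\vartheta$ by $C_1\vartheta$. Applying Lemma \ref{scale} before and after, we see that $A(X)$ changes by $O(1/\lambda)$. The number $\lambda_0$ is unchanged, and $\lambda$ is at least halved.

We repeat this until the first case applies. In each step, we have $\lambda>e^{\lambda_0/(8C_1)}$. So the errors add up to $O(e^{-\lambda_0/(8C_1)})$.
\end{proof}

\section{Relationship with Malle's conjecture}\label{sec-malle}

It remains to deduce the results of the introduction. A $G$-extension $L$ corresponds to $n/\#\mathrm{Aut}(L)$ homomorphisms $\Gamma_K\ra G$, so it suffices to count homomorphisms. We always split the count according to the conjugacy classes of the restrictions at $S_0$. In each of the finitely many parts, the primes in $S_0$ contribute a fixed factor to each invariant.

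\begin{proof}[Proof of Theorem \ref{main}]
Take $D=G\times U_n$. The surjections to $D$ correspond to the fields that are linearly disjoint from $K(\mu_n)$. For b), let $S_0$ contain all primes of norm at most $\max_{i\in T}x_i$, and apply Theorem \ref{general} with $\cC_0=\{c_i\mid i\notin T\}$. The claims about $C$ follow from Lemma \ref{positive}. For $T=\emptyset$, we apply that lemma to $f=(1,\chi)$.

For a), note that each type occurs at a prime outside $S_0$ once all $\delta X_i$ are large. By (\ref{generate}), we then have $D(f)=G\times U_n$. All these fields have the same number of automorphisms, so a) follows from b) by inclusion--exclusion.
\end{proof}

\begin{lemma}\label{hyperbola}
In Theorem \ref{general}, partition $\cC_0$ into sets of sizes $b_1,\dots,b_k$. Instead of bounding each $\Nm(\fa_c(f))$, require that the product of these norms over the $j$-th set is at most $Z_j$. As $\min_jZ_j\ra\infty$, the count is
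\[
(C+o(1))\prod_j\frac{Z_j(\log Z_j)^{b_j-1}}{(b_j-1)!} .
\]
\end{lemma}
\begin{proof}
We have $\cN(X)\ll\prod_cX_c$ for all $X_c\geq1$. By dyadic decomposition, the part of the region in which some norm is below a fixed bound contributes a term of lower order. Approximate the rest from inside and outside by boxes $\prod_c(X_c,(1+\delta)X_c]$. By Theorem \ref{general}, the count in such a box is $C+o(1)$ times its volume as $\min_cX_c\ra\infty$. Now let $\delta\ra0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{etale}]
For each realized $D$, apply Lemma \ref{hyperbola} to all types of $D$, grouped according to the $c_i$ that contains them. The constant is positive by Lemma \ref{positive}. (If $D\cap G=1$, there is just one homomorphism.) This gives the formula.

If some $b_i(D)\geq2$, then (\ref{heuristic}) fails when $X_i$ grows much faster than the other bounds. Conversely, if $D\neq G\times U_n$, then the proper subgroup $D\cap G$ misses some $c_i$. So when all $b_i(D)\leq1$, only the term $D=G\times U_n$ has order $X_1\cdots X_m$.
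\end{proof}

\begin{proof}[Proof of Corollary \ref{single}]
Fix the ideals $\fa_c(f)$ for the types $c\subseteq c_i$ with $h_i>a$, and add their primes to $S_0$. By Lemma \ref{hyperbola}, the corresponding count is $(C'+o(1))X^{1/a}(\log X)^{b-1}$ with $C'\geq0$. Since $D$ is realized, Lemma \ref{positive} gives $C'>0$ for some choice of the ideals.

For the original $S_0$, the bound $\cN(X)\ll\prod_cX_c$ and dyadic decomposition show that the choices in which one of these ideals has norm above $M$ contribute $O(M^{-\varepsilon}X^{1/a}(\log X)^{b-1})$ for some $\varepsilon>0$. We may therefore sum the asymptotics over all choices.
\end{proof}

\end{document}
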